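\documentclass[10pt,oneside,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\K{{\mathbb K}}
\newcommand\Hy{{\mathbb H}}
\newcommand\CP{{\mathbb {CP}}}
\newcommand\Oc{{\mathcal O}}
\newcommand\SO{{\rm SO}}
\newcommand\U{{\rm U}}
\newcommand\pr{{\rm pr}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}

\begin{document}
\title{Blow-ups and simply-connected symplectic Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed symplectic manifold is called Fano, or monotone, if the class
of its symplectic form is the first Chern class. We resolve twistor
orbifolds of products of hyperbolic $6$-spaces by blow-ups which
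preserve this condition. In every even dimension at least $24$ this
gives infinitely many homotopy types of simply-connected symplectic
Fano manifolds which are not K\"ahler. From dimension $36$ on, they do
not even have the real cohomology ring of a K\"ahler manifold. We also
prove that every finite group is the fundamental group of a symplectic
Fano manifold.
\end{abstract}
\maketitle

\section{Introduction}
Let $(X,\omega)$ be a closed symplectic manifold of dimension $2n$. It
is called {\em symplectic Fano}, or {\em monotone}, if
$c_1(X)=[\omega]$ in $H^2(X,\R)$. When $\omega$ is a K\"ahler form this
means that $X$ is a Fano variety, and strong restrictions follow: $X$
is simply-connected \cite{Ko}, and in each dimension there are only
finitely many deformation types \cite{KMM}. One would like to know how
much of this is a consequence of symplectic geometry alone.

In real dimension $4$ nothing new occurs, since a symplectic Fano
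$4$-manifold is diffeomorphic to a del Pezzo surface (see \cite{OO},
which builds on work of Gromov, McDuff and Taubes). In dimension $6$
there are results in the same direction in the presence of a
Hamiltonian circle action \cite{FP3,LP}. In dimension $12$ and higher
the picture changes. Reznikov \cite{Re} showed that twistor spaces of
hyperbolic manifolds are symplectic, and Fine and Panov \cite{FP1}
observed that they are Fano when the base has even dimension at least
$6$. These manifolds are not K\"ahler because their fundamental groups
are hyperbolic lattices. This leaves open the simply-connected case:
is a simply-connected symplectic Fano manifold K\"ahler, and are there
only finitely many of them in each dimension? As far as we know, no
counterexample to either statement has been given. We answer both
questions in the negative.

\smallskip
\noindent {\bf Theorem \ref{main}} {\em For every $n\geq 12$ there are
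infinitely many pairwise non homotopy equivalent simply-connected
symplectic Fano manifolds $(X,\omega)$ of dimension $2n$ such that
$[\omega]$ does not have the hard Lefschetz property. In particular
$\omega$ is not a K\"ahler form. For $n\geq 18$ they can be chosen so
that no compact K\"ahler manifold has the real cohomology ring of $X$.}

\smallskip
The method is the one used by Fino and Tomassini \cite{FT} for strong
K\"ahler with torsion metrics. They prove that this structure survives
blow-ups, deduce that it lifts to a resolution of an orbifold, and
obtain a simply-connected example by resolving the quotient of a torus
by $-1$. The fundamental group disappears because it is generated by
elements with fixed points. Related constructions are due to Joyce
\cite{J} for exceptional holonomy, and to Fine and Panov
\cite{FP1,FP2}, who resolved twistor spaces of hyperbolic $4$-orbifolds
to get symplectic $6$-manifolds with $c_1=0$. Symplectic resolutions of
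several classes of orbifolds are constructed in \cite{CFM,NP,MuR}.

In these constructions the exceptional divisors are small. For the Fano
condition we have no such freedom, because the area of an exceptional
line must equal its Chern number. So we need orbifolds whose singular
components are far from each other, and whose orbifold fundamental
group is nevertheless generated by the isotropy groups. The first
requirement is met by congruence subgroups of an arithmetic lattice. To
meet the second one at the same time, we replace hyperbolic space by a
product of hyperbolic spaces and use the normal subgroup theorem of
Margulis \cite{Ma}.

In Section \ref{twistor} we describe the twistor space of $\Hy^6$ as a
vector bundle with a global Hamiltonian circle action. This allows us,
in Section \ref{blowup}, to blow up a twistor fibre by any prescribed
amount. In Section \ref{orbifolds} we construct the Fano resolutions and
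compute their fundamental groups. The simply-connected examples are
obtained in Section \ref{examples}, and their cohomology is studied in
Section \ref{lefschetz}. In the last section we prove the following

\smallskip
\noindent {\bf Theorem \ref{finite}} {\em Every finite group is the
fundamental group of a symplectic Fano manifold.}

\smallskip
\noindent Our construction needs at least two hyperbolic factors, and it
says nothing about real dimensions from $6$ to $22$. Cohomology is taken
with real coefficients throughout.

\section{The twistor space of hyperbolic space}\label{twistor}
We first fix the notation. Let $G_1=\SO^0(6,1)$ and
$\Hy^6=G_1/\SO(6)$. Write the Lie algebra of $G_1$ as
$\mathfrak{so}(6)\oplus\mathfrak p$, where $\mathfrak p$ consists of the
endomorphisms $\hat v$, $v\in\R^6$, of $\R e_0\oplus\R^6$ given by
$\hat v e_0=v$ and $\hat v u=\la v,u\ra e_0$ for $u\in\R^6$. The
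invariant form $B(A,A')=-{\rm tr}(AA')$ is positive definite on
$\mathfrak{so}(6)$ and negative definite on $\mathfrak p$.

Let $J_0\in\mathfrak{so}(6)$ be the standard complex structure of
$\R^6$. Its centralizer in $G_1$ is $\U(3)$, and the {\em twistor space}
of $\Hy^6$ is
$$
Z_1=G_1/\U(3)\longrightarrow\Hy^6 .
$$
The fibre over the base point is $F=\SO(6)/\U(3)\cong\CP^3$, which we
regard as the set of complex structures $J=kJ_0k^{-1}$, $k\in\SO(6)$.
Consider the left-invariant $1$-form $\theta=B(J_0,g^{-1}dg)$ on $G_1$.
For a constant $c>0$, the form $-c\,d\theta$ descends to a closed
invariant $2$-form $\omega_1$ on $Z_1$. The next result is contained in
\cite{Re,FP1}. We include the proof because we need it at the level of
forms.

\begin{prop}\label{chern}
The form $\omega_1$ is symplectic and has an invariant compatible almost
complex structure. For a suitable $c>0$, it is the Chern form of an
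invariant connection on the anticanonical bundle.
\end{prop}
\begin{proof}
The tangent space at the base point is $\mathfrak q\oplus\mathfrak p$,
where $\mathfrak q\subset\mathfrak{so}(6)$ consists of the matrices
anticommuting with $J_0$. On it we have
$\omega_1(A,A')=c\,B([J_0,A],A')$. Define $IA=J_0A$ on $\mathfrak q$ and
$I\hat v=-\widehat{J_0v}$ on $\mathfrak p$. Since $[J_0,A]=2J_0A$ on
$\mathfrak q$ and $[J_0,\hat v]=\widehat{J_0v}$, the signs of $B$ show
that $I$ is compatible with $\omega_1$. It commutes with $\U(3)$.

A character of $\U(3)$ defines a homogeneous line bundle on $Z_1$. This
bundle has an invariant connection whose connection form is a multiple
of $\theta$, the factor being proportional to the weight of the
character on the circle $e^{tJ_0}$. This circle acts with weight $2$ on
$(\mathfrak q,I)\cong\C^3$ and with weight $-1$ on
$(\mathfrak p,I)\cong\C^3$. Hence $\det\mathfrak q$ has weight $6$, and
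the anticanonical character has weight $3$. The first one gives the
anticanonical bundle of $\CP^3$ on $F$, so its Chern form is a positive
multiple of $\omega_1$. The same is then true for the second one, and
we choose $c$ so that the multiple is $1$.
\end{proof}

\noindent We keep this value of $c$. Set $\omega_F=\omega_1\vert_F$.

\begin{prop}\label{model}
There is an $\SO(6)$-equivariant diffeomorphism $Z_1\cong F\times\R^6$
under which
\begin{equation}\label{form}
\omega_1=\omega_F-c\,d\la Jw,dw\ra ,\qquad (J,w)\in F\times\R^6 ,
\end{equation}
and $(J,w)$ lies over a point at distance $\rho$ from the base point of
$\Hy^6$, where $\vert w\vert=2\sinh(\rho/2)$. The circle action
$(J,w)\mapsto(J,e^{-2\pi tJ}w)$, $t\in\R/\Z$, is Hamiltonian, with moment
map $\mu_1=2\pi c\,\vert w\vert^2$.
\end{prop}
\begin{proof}
By the Cartan decomposition, $(kJ_0k^{-1},v)\mapsto e^{\hat v}k\,\U(3)$
is a diffeomorphism $F\times\R^6\to Z_1$. For $g=e^{\hat v}k$ and
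$J=kJ_0k^{-1}$,
$$
\theta=B(J_0,k^{-1}dk)+B(J,e^{-\hat v}de^{\hat v}).
$$
Let $\rho=\vert v\vert$. One has
$({\rm ad}\,\hat v)^3\hat u=\rho^2[\hat v,\hat u]$ and
$B(J,[\hat v,\hat u])=-2\la Jv,u\ra$. The $\mathfrak{so}(6)$-component of
$e^{-\hat v}de^{\hat v}=\sum_{i\geq0}\frac{(-{\rm ad}\,\hat v)^i}{(i+1)!}\,d\hat v$
is therefore $-\rho^{-2}(\cosh\rho-1)[\hat v,d\hat v]$, and
$$
B(J,e^{-\hat v}de^{\hat v})=2\,\frac{\cosh\rho-1}{\rho^2}\,\la Jv,dv\ra
=\la Jw,dw\ra,\qquad w=\frac{2\sinh(\rho/2)}{\rho}\,v .
$$
The map $v\mapsto w$ is a diffeomorphism of $\R^6$, and \eqref{form}
follows.

Put $\beta=\la Jw,dw\ra$. We have
$d(e^{-sJ}w)=e^{-sJ}dw-\sin s\,(dJ)w$. Both $dJ$ and $J\,dJ$ are
skew-symmetric, so $(dJ)w$ is orthogonal to $w$ and to $Jw$. Thus the
circle action preserves $\beta$. If $\xi$ is its generator, then
$\beta(\xi)=-2\pi\vert w\vert^2$ and
$i_\xi\omega_1=c\,d(\beta(\xi))=-d\mu_1$.
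\end{proof}

\section{Blow-up of a twistor fibre}\label{blowup}
From now on $r\in\{2,3\}$, and
$$
G=G_1^r,\qquad D=(\Hy^6)^r,\qquad Z=Z_1^r,\qquad
\omega=\omega_1+\dots+\omega_r ,
$$
where $\omega_j$ is the symplectic form of the $j$-th factor. We denote
by $\pr:Z\to D$ the projection and by $o\in D$ the base point. Thus $Z$
has real dimension $12r$, and the normal bundle of the fibre
$F^r=\pr^{-1}(o)$ has complex rank
$$
m=3r .
$$
By Proposition \ref{model}, $Z\cong F^r\times\R^{6r}$ carries a diagonal
circle action which fixes $F^r$ and is free elsewhere. Its moment map
$\mu=\mu_1+\dots+\mu_r$ is proper, non-negative and
$\SO(6)^r$-invariant.

Let $\iota=(-1,\dots,-1)\in\SO(6)^r$. It acts on $D$ as the geodesic
symmetry at $o$. We call the conjugates of $\iota$ in $G$ {\em point
reflections}, and the unique fixed point of such an element its {\em
centre}. On $Z$ the element $\iota$ acts by $(J,w)\mapsto(J,-w)$, that
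is, as the element $-1$ of the circle.

For $\lambda>0$, let $N_\lambda$ be the symplectic cut \cite{Le} of
$(Z\setminus F^r)/\iota$ with respect to the free action of
$S^1/\{\pm1\}$, in which we keep the side $\mu\geq\lambda$. It is a
smooth symplectic manifold. It contains the symplectic hypersurface
$E=\mu^{-1}(\lambda)/S^1$, whose complement is symplectomorphic to
$\{\mu>\lambda\}/\iota$, and it is diffeomorphic to a complex line bundle
over $E$. The manifold $E$ is a $\CP^{m-1}$-bundle over $F^r$, so it is
simply-connected. Since $\mu$ is unbounded, every value of $\lambda$ is
allowed.

\begin{prop}\label{line}
Let $\ell$ be a line in a fibre of $E\to F^r$. Then
$$
[\omega]\cdot\ell=\lambda,\qquad E\cdot\ell=-2,\qquad
c_1(N_\lambda)\cdot\ell=m-2 .
$$
\end{prop}
\begin{proof}
Fix $J\in F^r$. By \eqref{form}, the slice $\{J\}\times\R^{6r}$ is an
invariant symplectic submanifold. It is linearly isomorphic to the
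standard $\C^m$ with the scalar circle action and $\mu=\pi\vert z\vert^2$.
The corresponding cut of $(\C^m\setminus\{0\})/\{\pm1\}$ is the total
space of $\Oc(-2)\to\CP^{m-1}$, with lines of area $\lambda$. This gives
the first two equalities, and shows that the first Chern class of the
cut slice takes the value $m-2$ on $\ell$.

The slice contracts equivariantly to $(J,0)$, where the circle acts
trivially on the normal space $T_JF^r$. So the symplectic normal bundle
of the slice is equivariantly trivial, with trivial action on the fibre.
It descends to the normal bundle of the cut slice in $N_\lambda$, which
is therefore trivial. The third equality follows.
\end{proof}

\noindent In what follows we take $\lambda=m-2$, and we fix $R>0$ such
that $\{\mu\leq\lambda+1\}$ projects into the ball of radius $R$ centred
at $o$.

\section{Twistor orbifolds and Fano resolutions}\label{orbifolds}
The orbifolds that we are going to resolve are the quotients of $Z$ by
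the following groups.

\begin{definition}\label{admissible}
An irreducible cocompact lattice $\Lambda\subset G$ is {\em admissible}
if
\begin{enumerate}
\item[i)] it contains $\iota$ and has a torsion-free subgroup $\Gamma$ of
index $2$;
\item[ii)] every non-trivial element of finite order in $\Lambda$ is a
point reflection;
\item[iii)] the centres of distinct point reflections in $\Lambda$ are at
distance greater than $2R+2$.
\end{enumerate}
\end{definition}
\noindent A subgroup of finite index of an admissible lattice is
admissible as soon as it contains $\iota$. We write $\Lambda^t$ for the
normal subgroup of $\Lambda$ generated by its point reflections.

\begin{theorem}\label{resolution}
If $\Lambda$ is admissible, then the orbifold $\Lambda\backslash Z$ has a
resolution $X(\Lambda)$ which is a symplectic Fano manifold of dimension
$12r$, and
$$
\pi_1(X(\Lambda))\cong\Lambda/\Lambda^t .
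$$
\end{theorem}
\begin{proof}
If $p=g\cdot o$ is the centre of a point reflection in $\Lambda$, set
$\mu_p=\mu\circ g^{-1}$. This does not depend on the choice of $g$. By
iii), the tubes $\{\mu_p\leq\lambda+1\}$ are disjoint. They are permuted
by $\Lambda$, and the stabilizer of each one is generated by the
corresponding reflection. By ii), $\Lambda$ acts freely on
$$
Z^0=Z\setminus\bigcup_p\{\mu_p\leq\lambda\}.
$$
Let $X^0=\Lambda\backslash Z^0$, and let $k$ be the number of
$\Lambda$-orbits of centres, which is finite. Then $X^0$ has $k$ ends,
each symplectomorphic to $\{\lambda<\mu<\lambda+1\}/\iota$. To each end we
glue a copy of the open set $\{\mu<\lambda+1\}$ of $N_\lambda$. The result
is a closed symplectic manifold $(X,\omega_X)=X(\Lambda)$ containing $k$
disjoint copies $E_1,\dots,E_k$ of $E$, whose complement is $X^0$.

By Proposition \ref{chern}, $c_1(X)-[\omega_X]$ restricts to zero on
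$X^0$. The exact sequence of the pair $(X,X^0)$ and the Thom isomorphism
give
$$
c_1(X)-[\omega_X]=\sum_{i=1}^k t_i[E_i],\qquad t_i\in\R .
$$
Evaluating on a line in a fibre of $E_i$ and using Proposition
\ref{line}, we get $-2t_i=m-2-\lambda=0$. Hence $X$ is symplectic Fano.

The manifold $Z$ is simply-connected, and $Z^0$ is obtained from it by
removing a locally finite family of disjoint tubes around submanifolds of
codimension $6r$. Thus $Z^0$ is simply-connected and
$\pi_1(X^0)=\Lambda$. Each piece that we glue is a disc bundle over $E$,
so it is simply-connected. It meets $X^0$ in a connected set with
fundamental group $\Z_2$, generated by the corresponding reflection. The
last assertion now follows from van Kampen's theorem.
\end{proof}

We will compare $X(\Lambda)$ with the closed manifolds
$$
M=\Gamma\backslash D,\qquad Y=\Gamma\backslash Z .
$$
The open set $Y^0=\Gamma\backslash Z^0$ is a double cover of $X^0$, and it
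is the complement of $k$ closed tubes in $Y$.

\begin{prop}\label{betti}
We have $b_2(X(\Lambda))\geq k$ and
$$
\chi(X(\Lambda))=4^r\left(\tfrac12\chi(M)+k\left(m-\tfrac12\right)\right).
$$
Consequently the sum of the Betti numbers of $X(\Lambda)$ tends to
infinity with the volume of $M$.
\end{prop}
\begin{proof}
The classes $[E_i]$ are linearly independent, as one sees by evaluating
them on lines. We have $\chi(Y)=4^r\chi(M)$ and $\chi(E_i)=4^rm$, and each
tube has Euler characteristic $4^r$. The formula follows from the
additivity of the compactly supported Euler characteristic. A bound on
the Betti numbers of $X(\Lambda)$ therefore bounds both $k$ and
$\vert\chi(M)\vert$. By the Chern--Gauss--Bonnet theorem,
$\vert\chi(M)\vert$ is a fixed positive multiple of the volume of $M$.
\end{proof}

\section{Simply-connected examples}\label{examples}
Let $\K$ be a totally real number field of degree $r+1$, with ring of
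integers $\Oc$ and embeddings $\sigma_0,\dots,\sigma_r$. Choose
$\delta\in\Oc$ with $\sigma_0(\delta)<0$ and
$\delta_j=\sigma_j(\delta)>0$ for $j=1,\dots,r$, and consider the
quadratic form
$$
q=x_1^2+\dots+x_6^2-\delta x_0^2 .
$$
It is positive definite at $\sigma_0$ and has signature $(6,1)$ at the
other places. After rescaling $x_0$, the embeddings
$\sigma_1,\dots,\sigma_r$ map $\SO(q,\K)$ injectively to $\SO(6,1)^r$. Set
$$
\Gamma(N)=\{\gamma\in\SO(q,\Oc)\cap G\,\,\vert\,\,\gamma\equiv1 \bmod N\}.
$$
These groups are irreducible cocompact lattices in $G$ (see
\cite[Section 5.5]{Mo}). They are normal in $\Gamma(1)$, and torsion-free
for $N\geq3$ by Minkowski's lemma. The matrix ${\rm diag}(1,-1,\dots,-1)$
belongs to $\Gamma(1)$ and is the reflection $\iota$. For $N\geq3$ we put
$$
\Lambda(N)=\Gamma(N)\rtimes\la\iota\ra .
$$

\begin{lemma}\label{congruence}
The lattice $\Lambda(N)$ is admissible for all large $N$. As
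$N\to\infty$, the volume of $\Gamma(N)\backslash D$ and the minimal
distance between distinct centres tend to infinity.
\end{lemma}
\begin{proof}
Let $s\neq1$ be an element of finite order in $\Lambda(N)$. As $\Gamma(N)$
is torsion-free, $s\equiv\iota \bmod N$ and $s^2=1$. The trace of $s$ is an
integer between $-7$ and $7$ which is congruent to $-5$ modulo $N$. If
$N>12$ it equals $-5$, so $s$ has a one-dimensional fixed space and is
$-1$ on its orthogonal complement. At each place $\sigma_j$, $j\geq1$, the
element $s$ is an isometry of finite order of $\Hy^6$. It has a fixed
point, and so it is the geodesic symmetry at that point. This proves ii).

Fix $L>0$ and a compact subset of $D$ which meets every
$\Gamma(1)$-orbit. Only finitely many non-trivial elements of $\Gamma(1)$
move some point of this set by at most $L$, and for large $N$ none of them
lies in $\Gamma(N)$. By normality, every non-trivial element of
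$\Gamma(N)$ then moves every point of $D$ by more than $L$. In particular
the volume tends to infinity. If $s\neq s'$ are point reflections in
$\Lambda(N)$ with centres $p,p'$, then $ss'\in\Gamma(N)$ moves $p'$ by
$2d(p,p')$. Hence $d(p,p')>L/2$.
\end{proof}

\noindent We now use the normal subgroup theorem
(see \cite[Chapter IV]{Ma}).

\begin{theorem}[Margulis]\label{margulis}
Let $\Lambda$ be an irreducible lattice in a connected semisimple Lie
group with trivial centre, no compact factors and real rank at least $2$.
Then every non-trivial normal subgroup of $\Lambda$ has finite index.
\end{theorem}

\noindent The group $G$ has real rank $r\geq2$. Thus, by Theorem
\ref{resolution}, $X(\Lambda)$ has finite fundamental group for every
admissible $\Lambda$.

\begin{theorem}\label{simply}
For large $N$ the lattice $\Lambda(N)^t$ is admissible, and
$X_N=X(\Lambda(N)^t)$ is a simply-connected symplectic Fano manifold of
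dimension $12r$. The sum of the Betti numbers of $X_N$ and the Chern
number $c_1^{6r}(X_N)$ tend to infinity with $N$.
\end{theorem}
\begin{proof}
The normal subgroup $\Lambda(N)^t$ contains $\iota$, so it has finite
index in $\Lambda(N)$ and is admissible. It is generated by its point
reflections, so $X_N$ is simply-connected by Theorem \ref{resolution}. The
assertion on the Betti numbers follows from Proposition \ref{betti} and
Lemma \ref{congruence}. Finally, for any fixed $t$ and large $N$, the set
$\{\lambda<\mu<t\}/\iota$ embeds symplectically in $X_N$. Its volume tends
to infinity with $t$, and $c_1^{6r}(X_N)=\int_{X_N}\omega_{X_N}^{6r}$.
\end{proof}

\noindent By \cite{KMM}, only finitely many of the $X_N$ can be homotopy
equivalent to a Fano variety. In the next section we find a direct
obstruction to K\"ahler metrics.

\section{Failure of the hard Lefschetz property}\label{lefschetz}
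Recall that a class $\kappa\in H^2(X)$ on a closed $2n$-manifold has the
{\em hard Lefschetz property} if multiplication by $\kappa^{n-i}$ is an
isomorphism $H^i(X)\to H^{2n-i}(X)$ for every $i\leq n$. Every K\"ahler
class has it. We will construct a class of degree $r$ which lies in the
kernel.

Forms on $D$ have a multidegree $(i_1,\dots,i_r)$. The $G$-invariant forms
are the linear combinations of products of the volume forms of the
factors. The following argument is in the spirit of \cite{MS}.

\begin{lemma}\label{vanishing}
Let $\Gamma\subset G$ be a torsion-free irreducible cocompact lattice and
$M=\Gamma\backslash D$. Then $H^i(M)=0$ for $0<i<r$, and every harmonic
$r$-form on $M$ has multidegree $(1,\dots,1)$.
\end{lemma}
\begin{proof}
Write $d=d_1+\dots+d_r$ according to the factors. The Laplacian is the sum
of the non-negative operators $d_jd_j^*+d_j^*d_j$, which preserve the
multidegree. So each homogeneous component $a$ of a harmonic form
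satisfies $d_ja=0$ for all $j$. If $a$ has degree $0$ in the $j$-th
factor, then its lift to $D$ is pulled back from the product of the other
factors. The projection of $\Gamma$ to the corresponding factor of $G$ is
dense, by irreducibility \cite[Corollary 5.21]{Ra}. Thus $a$ is
$G$-invariant, and it vanishes if its total degree lies between $1$ and
$5$.
\end{proof}

\noindent For the non-vanishing in degree $r$ we use the method of
Millson and Raghunathan \cite{MR}.

\begin{lemma}\label{cycles}
There is $N_0\geq3$ such that $H^r(\Gamma(N_0)\backslash D)\neq0$.
\end{lemma}
\begin{proof}
The field ${\mathbb L}=\K(\sqrt\delta)$ has $2r$ real places and one
complex place. By Chevalley's theorem \cite{Ch}, every subgroup of finite
index of its group of units contains all the units congruent to $1$ modulo
some integer. So we may choose $N_0\geq3$ such that every unit of
${\mathbb L}$ congruent to $1$ modulo $N_0$ is a square.

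Realize the $j$-th factor of $D$ as a sheet of the hyperboloid of
$\sigma_j(q)$, and let $\la\,,\ra_j$ be the associated bilinear form. For
$v\in\Gamma(N_0)e_1$ set
$$
H_v=\{(y_1,\dots,y_r)\in D\,\,\vert\,\,\la y_j,\sigma_j(v)\ra_j=0,\ j=1,\dots,r\}.
$$
This is a submanifold of codimension $r$, cooriented by its ordered
defining functions. Since $v\in\Oc^7$, $q(v)=1$ and $\sigma_0(q)$ is
definite, the family of the $H_v$ is locally finite. It is invariant under
$\Gamma(N_0)$, so its sum defines a class
$S\in H^r(\Gamma(N_0)\backslash D)$.

Let $A\subset D$ be the product of the geodesics
$t\mapsto\delta_j^{-1/2}\cosh t\,e_0+\sinh t\,e_1$. The elements of
$\Oc[\sqrt\delta]$ of norm $1$ over $\K$ act on the plane spanned by
$e_0,e_1$, by multiplication on $x_1+x_0\sqrt\delta$. By Dirichlet's unit
theorem they form a group of rank $r$. Those which lie in $\Gamma(N_0)$
form a subgroup of finite index, acting on $A$ as a lattice of
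translations. The quotient is an $r$-torus $T$ mapping to
$\Gamma(N_0)\backslash D$, and we claim that $S\cdot T\neq0$.

On the $j$-th geodesic the defining function of $H_v$ is
$$
f_j(t)=\sigma_j(v_1)\sinh t-\sqrt{\delta_j}\,\sigma_j(v_0)\cosh t .
$$
Assume that $H_v$ meets $A$. Then $\sigma_j(v_1^2-\delta v_0^2)\geq0$ for
$j\geq1$, and this also holds for $j=0$. Hence all the conjugates of
$$
v_2^2+\dots+v_6^2=1-(v_1^2-\delta v_0^2)
$$
lie in $[0,1]$. This number belongs to $N_0^2\Oc$, so it is zero. It
follows that $v_1+v_0\sqrt\delta$ is a unit congruent to $1$ modulo $N_0$,
and therefore a square. Thus
$\sigma_j(v_1)\pm\sqrt{\delta_j}\,\sigma_j(v_0)>0$, and $f_j'>0$ for every
$j\geq1$. So all the intersections of the $H_v$ with $A$ are transverse
and have the same sign. Since $H_{e_1}$ meets $A$, the claim follows.
\end{proof}

\begin{lemma}\label{invariant}
There are an integer $N_1\geq3$ and a non-zero harmonic $r$-form on $D$
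which is invariant under $\Lambda(N_1)$.
\end{lemma}
\begin{proof}
By Lemma \ref{cycles} there is a non-zero $\Gamma(N_0)$-invariant harmonic
$r$-form $a_0$. The group $G_\K=\SO(q,\K)\cap G$ is dense in $G$, as the
Cayley transform shows. Suppose that $g^*a_0+\iota^*g^*a_0=0$ for all
$g\in G_\K$, and hence for all $g\in G$. Then every point reflection sends
$a_0$ to $-a_0$. The products of two point reflections generate $G$, so
$a_0$ is $G$-invariant. This is impossible in degree $r$.

Choose then $g\in G_\K$ with $a=g^*a_0+\iota^*g^*a_0\neq0$. Let $e\in\Z$ be
a positive common denominator of $g$ and $g^{-1}$, and put $N_1=e^2N_0$.
Then $g\Gamma(N_1)g^{-1}\subset\Gamma(N_0)$ and $\iota$ normalizes
$\Gamma(N_1)$. So $a$ is invariant under $\Gamma(N_1)$ and under $\iota$.
\end{proof}

\begin{prop}\label{kernel}
Let $\Lambda\subset\Lambda(N_1)$ be admissible, $X=X(\Lambda)$ and $n=6r$.
There is a non-zero class $\alpha\in H^r(X)$ such that
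$\alpha\cup[\omega_X]^{n-r}=0$. If $r=3$, then $\alpha\cup\kappa^{n-r}=0$
for every $\kappa\in H^2(X)$.
\end{prop}
\begin{proof}
We use the manifolds $M$, $Y$ and $Y^0$ of Section \ref{orbifolds}. The
form $a$ of Lemma \ref{invariant} defines a non-zero $\iota$-invariant
class in $H^r(M)$. As $\iota$ preserves the orientation, there is an
$\iota$-invariant class $[a']\in H^{5r}(M)$ with $\int_Ma\wedge a'\neq0$.

The balls of radius $R+1$ around the centres project to disjoint embedded
balls of $M$. By the Poincar\'e lemma and averaging, we can represent
$[a]$ and $[a']$ by $\iota$-invariant forms which vanish on the closed
balls of radius $R$. Their pull-backs descend to closed forms with compact
support in $X^0$, and so they define classes $\alpha,\alpha'$ on $X$.
Integrating along the fibres of $Y\to M$ we get
$$
\int_X\alpha\cup\alpha'\cup[\omega_X]^{3r}
=\frac12\int_{F^r}\omega^{3r}\int_Ma\wedge a'\neq0 .
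$$
In particular $\alpha\neq0$.

The restriction $H^i(Y)\to H^i(Y^0)$ is an isomorphism for $i\leq6r-2$.
Hence every $b\in H^i(X)$ with $i\leq r$ determines a class
$b_Y\in H^i(Y)$, by restriction to $X^0$ and pull-back to $Y^0$. By the
Leray--Hirsch theorem, $H^*(Y)$ is generated over $H^*(M)$ by
$[\omega_1],\dots,[\omega_r]$. Let $\kappa\in H^2(X)$ be such that
\begin{equation}\label{kappa}
\kappa_Y=\sum_{j=1}^rc_j[\omega_j],\qquad c_j\in\R .
\end{equation}
This holds for $\kappa=[\omega_X]$. If $r=3$ it holds for every $\kappa$,
because $H^2(M)=0$ by Lemma \ref{vanishing}.

For any $b\in H^r(X)$ we have
$$
\int_X\alpha\cup\kappa^{n-r}\cup b
=\frac12\int_Y\pr^*[a]\cup\kappa_Y^{n-r}\cup b_Y .
$$
By \eqref{kappa}, the right-hand side is a sum of terms
$\int_Ma\wedge b'\wedge\eta$. Here $b'$ is a closed form of degree at most
$r$, and $\eta$ is the fibre integral of a polynomial in the $\omega_j$.
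The form $\eta$ is $G$-invariant and has degree at least $4r>0$, so each
of its terms contains the volume form of some factor. Since $a$ has
multidegree $(1,\dots,1)$, we have $a\wedge\eta=0$. Poincar\'e duality now
gives $\alpha\cup\kappa^{n-r}=0$.
\end{proof}

\noindent We can now prove the main result.

\begin{theorem}\label{main}
For every $n\geq 12$ there are infinitely many pairwise non homotopy
equivalent simply-connected symplectic Fano manifolds $(X,\omega)$ of
dimension $2n$ such that $[\omega]$ does not have the hard Lefschetz
property. In particular $\omega$ is not a K\"ahler form. For $n\geq 18$
they can be chosen so that no compact K\"ahler manifold has the real
cohomology ring of $X$.
\end{theorem}
\begin{proof}
Take $r=2$ if $n<18$ and $r=3$ otherwise, and put $h=n-6r$. Let $N$ run
through the large multiples of $N_1$, and set
$$
X=X_N\times(S^2)^h,
$$
where each sphere has area $2$. By Theorem \ref{simply}, these are
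simply-connected symplectic Fano manifolds with unbounded Betti numbers,
so they represent infinitely many homotopy types.

Any class in $H^2(X)$ is of the form $\kappa+\tau$, with
$\kappa\in H^2(X_N)$ and $\tau^{h+1}=0$. Every non-zero term in the
expansion of $(\kappa+\tau)^{n-r}$ is divisible by $\kappa^{6r-r}$. Let
$\alpha\neq0$ be the class of Proposition \ref{kernel}. Then
$\alpha\cup(\kappa+\tau)^{n-r}=0$ when $\kappa+\tau$ is the symplectic
class, and for all classes when $r=3$. In the latter case no element of
$H^2(X)$ has the hard Lefschetz property.
\end{proof}

\section{Examples with finite fundamental group}\label{finitegroups}
Finally we show that Kobayashi's theorem \cite{Ko} fails in the symplectic
setting for every non-trivial finite group. We begin with groups of prime
order.

\begin{prop}\label{cyclic}
For every prime $p$ there is a simply-connected symplectic Fano manifold
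$W_p$ of dimension $24$ with a free symplectic action of $\Z_p$.
\end{prop}
\begin{proof}
Take $r=2$ and fix $N$ such that $\Lambda(N)$ is admissible. Choose a prime
ideal $\mathfrak l$ of $\Oc$, not dividing $2\delta N$, whose norm is
congruent to $1$ modulo $4p$. Any prime of $\K$ which splits completely in
$\K(e^{2\pi i/4p})$, with finitely many exceptions, will do. Over
$\Oc/\mathfrak l$ the form $x_1^2+x_2^2$ is split, so its special
orthogonal group is cyclic of order divisible by $2p$. Let $u$ be an
element of order $p$ in this group which is a square. We view it in
$\SO(q,\Oc/\mathfrak l)$, where it commutes with $\iota$ and generates a
group $C$ not containing $\iota$.

By Hensel's lemma, $u$ lifts to a square in $\SO(q,\Oc_{\mathfrak l})$,
which has trivial spinor norm. We apply strong approximation for the
spinor kernel of an indefinite form in at least three variables
\cite[104:4]{OM}. It gives $\gamma\in\SO(q,\Oc)$ of trivial spinor norm
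with $\gamma\equiv1 \bmod N$ and $\gamma\equiv u \bmod \mathfrak l$. Having
trivial spinor norm, $\gamma$ lies in $G$, and so $\gamma\in\Gamma(N)$.

Let $\Lambda$ be the subgroup of $\Lambda(N)$ formed by the elements whose
reduction modulo $\mathfrak l$ lies in $C\times\la\iota\ra$. It is
admissible, and the projection to $C$ gives a surjective homomorphism
$\phi:\Lambda\to C$. We claim that $\phi(s)=1$ for every point reflection
$s\in\Lambda$. This is clear if $p$ is odd. If $p=2$, then $u$ and $u\iota$
have traces $3$ and $-1$, whereas $s$ has trace $-5$, and the claim follows
because $\mathfrak l$ does not divide $2$.

Hence the finite group $\pi_1(X(\Lambda))=\Lambda/\Lambda^t$ has order
divisible by $p$, and it contains an element of order $p$. We take $W_p$ to
be the universal cover of $X(\Lambda)$.
\end{proof}

\begin{theorem}\label{finite}
Every finite group is the fundamental group of a symplectic Fano manifold.
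\end{theorem}
\begin{proof}
Let $\Pi$ be a non-trivial finite group. We use the standard coinduction of
actions. For each subgroup $C\subset\Pi$ of prime order $p$, let $C$ act
freely on $W_p$ as in Proposition \ref{cyclic}, and set
$$
W_C=\{f:\Pi\to W_p\,\,\vert\,\,f(ug)=u\cdot f(g)\ \text{for all } u\in C,\ g\in\Pi\}
\cong W_p^{[\Pi:C]} .
$$
The group $\Pi$ acts on $W_C$ by $(g'f)(g)=f(gg')$, preserving the product
symplectic form. If $u\in C$ is non-trivial, then
$(uf)(1)=u\cdot f(1)\neq f(1)$, so $u$ has no fixed point on $W_C$.

Every non-trivial element of $\Pi$ has a power of prime order. Therefore
$\Pi$ acts freely on $W=\prod_CW_C$, which is a simply-connected symplectic
Fano manifold. The quotient $W/\Pi$ has fundamental group $\Pi$, and it is
symplectic Fano because $H^2(W/\Pi)\to H^2(W)$ is injective.
\end{proof}

\end{document}
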